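# TRANSPORTATION INEQUALITIES AND THE ISOMORPHISM PROBLEM FOR STATIONARY LOG-CONCAVE SEQUENCES

Claude

*Autonomous unpublished manuscript*

We prove that every ergodic stationary sequence with log-concave finite-dimensional laws is isomorphic to the Gaussian sequence with the same covariance. The absolutely continuous part of such a sequence is Bernoulli, and its singular part is itself Gaussian. We also obtain a transportation cost-information inequality under a bound on the spectral density alone, and the Bernoulli property for extremal Gibbs measures of convex Hamiltonians.

## 1. Introduction and questions

Let $W_2$ denote the quadratic Wasserstein distance on $\mathbb R^N$ and $H(\nu/\mu)$ the relative entropy. As in Djellout, Guillin and Wu [8], we write $\mu\in T_2(C)$ when

$$W_2(\nu,\mu)^2\le 2C\,H(\nu/\mu)\qquad\text{for all }\nu. \tag{1.1}$$

A central problem of [8] is to obtain such inequalities for dependent sequences, uniformly in their length. The solution given there assumes that the conditional laws depend on the past in a contracting way. The qualitative form of the problem belongs to ergodic theory. By Marton and Shields [17], an asymptotic concentration property characterizes the finite-valued stationary sequences that are *Bernoulli*, that is, isomorphic to an i.i.d. sequence.

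For Gaussian sequences no condition on conditional laws is needed, because the covariance decides both matters. We ask how much of this is due to convexity alone.

Let $X=(X_g)_{g\in\mathbb Z^d}$ be a stationary field with values in $\mathbb R^m$. We call it *log-concave* if each of its finite subfamilies has a log-concave law, possibly carried by an affine subspace. All moments are then finite, and we take $X$ centered. Let $\mathcal H$ be the closed real linear span of its coordinates in $L^2$. Log-concavity is preserved by linear maps and weak limits [4], so every finite family of elements of $\mathcal H$ is log-concave.

The shifts act on $\mathcal H$ by orthogonal operators $U^g$. Put $\mathbb T=\mathbb R/\mathbb Z$ and $e(s)=e^{2\pi is}$. The spectral measure $\sigma_u$ of $u\in\mathcal H$ is defined by

$$\mathbb E[u\,U^gu]=\int_{\mathbb T^d}e(g\cdot\theta)\,d\sigma_u(\theta).$$

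According as $\sigma_u$ is absolutely continuous, singular continuous or purely atomic, we get an invariant orthogonal decomposition $\mathcal H=\mathcal H_{ac}\oplus\mathcal H_{sc}\oplus\mathcal H_{pp}$. Projecting the coordinates gives

$$X=X^{ac}+X^{sc}+X^{pp}. \tag{1.2}$$

This corresponds to the Lebesgue decomposition of the matrix spectral measure $F$ of $X$. The three fields are uncorrelated, and together they generate the same $\sigma$-field as $X$.

Our starting point is the recent solution of the Kannan–Lovász–Simonovits conjecture [2, 3, 23].

**THEOREM 1.1** (Bizeul, Klartag and Lehec [3]). *There are constants $C_0$ and $(K_k)_{k\ge2}$, independent of $N$, with the following properties. Let $\mu$ be a centered log-concave law on $\mathbb R^N$.*

(a) *If $\operatorname{Cov}(\mu)\le I$, then $\operatorname{Var}_\mu f\le C_0\int|\nabla f|^2d\mu$ for all locally Lipschitz $f\in L^2(\mu)$.*

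(b) *If $\operatorname{Cov}(\mu)=I$, then the $k$th cumulant tensor satisfies $\|\kappa_k(u,\cdot,\dots,\cdot)\|_{\rm HS}\le K_k|u|$ for all $u\in\mathbb R^N$.*

If moreover all linear functionals are uniformly subgaussian, then (1.1) holds with a dimension-free constant [19]. Without that assumption it already fails for independent exponential variables.

**QUESTION 1.** Does a bound on the spectral density of a log-concave field imply a transportation cost-information inequality that is uniform over windows?

For general stationary sequences the spectrum says little about the dynamics. There are sequences of zero entropy with Lebesgue spectrum, and K-automorphisms that are not Bernoulli [21].

**QUESTION 2.** Is a log-concave field with absolutely continuous spectral measure Bernoulli?

Every spectral measure is realized by a Gaussian sequence. Non-Gaussian log-concave examples are easy to find when $F$ is absolutely continuous (moving averages) or atomic (random trigonometric sums).

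**QUESTION 3.** Which log-concave sequences have singular continuous spectral measure?

Our main result answers the last two questions.

**THEOREM 1.2.** *Let $X$ be a centered stationary log-concave field on $\mathbb Z^d$.*

(i) *The three fields in* (1.2) *are independent.*

(ii) *Unless it vanishes, $X^{ac}$ is isomorphic to a Bernoulli shift of infinite entropy.*

(iii) *If $d=1$, then $X^{sc}$ is Gaussian.*

(iv) *If $d=1$, then $X$ is ergodic if and only if $F$ has no atoms. In that case $X$ is isomorphic to the Gaussian sequence with the same covariance.*

No Markov, mixing, smoothness or strict convexity assumption is made. For Gaussian fields, (i) and (ii) are classical. The closest result to (iii) that we know is the theorem of Foiaş and Strătilă [11]: an ergodic sequence whose spectral measure is continuous and carried by a symmetrized Kronecker set is Gaussian. Log-concavity removes the arithmetic condition altogether.

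Section 2 collects two estimates on log-concave laws observed in Gaussian noise and answers Question 1. Section 3 proves (ii) by solving an innovation equation. That equation is Eldan's stochastic localization [10], in the Bayesian form of [9]. The idea of using its strong solutions to construct factors of i.i.d. fields is due to Nam, Sly and Zhang [18], who applied it to the Ising model on trees. Section 4 proves (i) and (iii), by combining Theorem 1.1(b) with a lemma of Host [14] from the theory of multiple mixing. Sections 5 and 6 contain the applications to sequences and to Gibbs measures.

## 2. Log-concave laws observed in Gaussian noise

In this section $\mu$ is a centered log-concave law on $\mathbb R^N$ and $\xi$ has law $\mu$. For $t>0$ put $Y=t\xi+\sqrt t\,G$, where $G$ is an independent standard Gaussian vector. The conditional law of $\xi$ given $Y=y$ is

$$\mu_{t,y}(dx)\propto e^{\langle y,x\rangle-t|x|^2/2}\,\mu(dx).$$

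We denote its mean by $b_t(y)$.

### 2.1. Two estimates

**LEMMA 2.1.** *For all $y,y'$ we have $\mu_{t,y}\in T_2(1/t)$ and*

$$|b_t(y)-b_t(y')|\le W_2(\mu_{t,y},\mu_{t,y'})\le|y-y'|/t .$$

PROOF. On the affine hull of its support, $\mu_{t,y}$ is $t$-uniformly log-concave. It therefore satisfies $T_2(1/t)$ and the corresponding log-Sobolev inequality (see [1]). The logarithm of $d\mu_{t,y'}/d\mu_{t,y}$ is affine with slope at most $|y-y'|$, so

$$H(\mu_{t,y'}/\mu_{t,y})\le|y-y'|^2/(2t).$$

The bound on $W_2$ follows, and $W_2$ dominates the distance between the means. □

The next lemma is a known consequence of the Poincaré inequality [5, 15].

**LEMMA 2.2.** *If $\operatorname{Cov}(\mu)\le I$, then for every $f\in L^2(\mu)$,*

$$\operatorname{Var}\mathbb E[f(\xi)\mid Y]\le\frac{C_0t}{1+C_0t}\operatorname{Var}f(\xi). \tag{2.1}$$

PROOF. Let $\phi$ be bounded and $h(x)=\mathbb E\phi(tx+\sqrt tG)$. Then $\nabla h(x)=\sqrt t\,\mathbb E[G\,\phi(tx+\sqrt tG)]$. Bessel's inequality gives $|\nabla h(x)|^2\le t\operatorname{Var}(\phi(Y)\mid\xi=x)$. By Theorem 1.1(a),

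$$\operatorname{Var}h(\xi)\le C_0t\,\bigl(\operatorname{Var}\phi(Y)-\operatorname{Var}h(\xi)\bigr).$$

Hence conditional expectation given $\xi$ has squared norm at most $C_0t/(1+C_0t)$ on centered functions of $Y$. Its adjoint is conditional expectation given $Y$. □

### 2.2. A transportation cost-information inequality

**THEOREM 2.3.** *Assume $\operatorname{Cov}(\mu)\le S\,I$. There is a convex set $A$ with $\mu(A)\ge1-9N^{-1/2}$ such that every probability measure $\nu$ carried by $A$ satisfies*

$$W_2(\nu,\mu)^2\le C\,S\,\Bigl(\sqrt{N\bigl(1+H(\nu/\mu)\bigr)}+H(\nu/\mu)\Bigr), \tag{2.2}$$

*where $C$ is a universal constant.*

PROOF. We may take $S=1$. Let $\gamma_t=\mathcal N(0,tI)$, and let $q_t^\nu$ be the law of $Y$ when $\xi$ has law $\nu$. The function

$$L_t(y)=\log\frac{dq_t^\mu}{d\gamma_t}(y)=\log\int e^{\langle y,x\rangle-t|x|^2/2}\,d\mu(x)$$

is convex with gradient $b_t$. By (2.1), $\mathbb E|b_t(Y)|^2\le C_0tN$. The Gaussian log-Sobolev inequality gives $H(q_t^\mu/\gamma_t)\le C_0t^2N/2$.

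Put $\ell_t(x)=\mathbb EL_t(tx+\sqrt tG)$. This function is convex, its $\mu$-mean is $H(q_t^\mu/\gamma_t)$, and $\nabla\ell_t(x)=t\,\mathbb E[b_t(Y)\mid\xi=x]$. Theorem 1.1(a) yields $\operatorname{Var}_\mu\ell_t\le C_0^2t^3N$. By Chebyshev's inequality,

$$\mu(\ell_t>C_0t^2N)\le 4/(tN).$$

Let $A$ be the set on which $|x|^2\le N^{3/2}$ and $\ell_t\le C_0t^2N$ for every $t=2^{-j}$ in $[N^{-1/2},1]$. It is convex, and $\mu(A^c)\le9N^{-1/2}$.

Let $\nu(A)=1$ and $H=H(\nu/\mu)<\infty$. For each of these values of $t$,

$$H(q_t^\nu/\gamma_t)=H(q_t^\nu/q_t^\mu)+\int\ell_t\,d\nu\le H+C_0t^2N.$$

Introduce $\nu'=\int\mu_{t,y}\,dq_t^\nu(y)$; a similar mixture is used in [16]. Couple the two conditional laws of $\xi$ given $Y=y$. Lemma 2.1 and the chain rule for entropy give $W_2(\nu,\nu')^2\le2H/t$. Lemma 2.1 and $\gamma_t\in T_2(t)$ give

$$W_2(\nu',\mu)\le\frac1t\,W_2(q_t^\nu,q_t^\mu)\le\sqrt{\frac{2(H+C_0t^2N)}t}+\sqrt{C_0tN}.$$

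Thus $W_2(\nu,\mu)^2\le C'(H/t+tN)$. Take for $t$ the smallest power of $2$ that is at least $\min\{1,\sqrt{(1+H)/N}\}$. □

**REMARK 2.4.** If a log-concave field has spectral density at most $S\,I$, then (2.2) applies to each window. An information $h$ per coordinate then costs at most $CS(\sqrt h+h)+o(1)$ per coordinate. This answers Question 1. Some restriction on $\nu$ is necessary: translating one exponential coordinate by $r$ gives $W_2=H=r$. We do not claim that the modulus $\sqrt h$ is optimal. In particular, (2.2) is far from the sharp inequality conjectured by Latała and Wojtaszczyk [24], which we do not prove.

## 3. Absolutely continuous spectrum: the Bernoulli property

We write $T^g$ for the shifts. A field is a *factor of i.i.d.* if it has the law of $(\Phi(T^gB))_g$, where $B$ is an i.i.d. field with values in a standard Borel space and $\Phi$ is measurable.

We use two theorems of Ornstein [20], extended to $\mathbb Z^d$ in [22]. A nontrivial factor of a Bernoulli shift is isomorphic to a Bernoulli shift. Two Bernoulli shifts with the same entropy, finite or infinite, are isomorphic.

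**THEOREM 3.1.** *A centered stationary log-concave field $X\not\equiv0$ on $\mathbb Z^d$ is a factor of i.i.d. if and only if its spectral measure is absolutely continuous. It is then isomorphic to a Bernoulli shift of infinite entropy.*

PROOF. A Bernoulli shift has Lebesgue spectrum on centered functions, which gives the necessity. Assume now that $F$ has a density $f$.

*Step 1. Reduction to bounded density.* Write the spectral representation $X_g=\int e(g\cdot\theta)\,d\zeta(\theta)$ and set

$$Z_g=\int e(g\cdot\theta)\,(I+f(\theta))^{-1/2}\,d\zeta(\theta).$$

Since $f(-\theta)=\overline{f(\theta)}$, this field is real. Its coordinates belong to $\mathcal H$, so it is log-concave. Its spectral density is $f(I+f)^{-1}\le I$, so every window of $Z$ has covariance at most $I$. The filter $(I+f)^{1/2}$ recovers $X$ from $Z$. It is therefore enough to treat $Z$.

*Step 2. The innovation.* Let $(W_g)$ be independent Brownian motions in $\mathbb R^m$, independent of $Z$, and put

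$$Y_g(t)=tZ_g+W_g(t),\qquad b_g(t)=\mathbb E[Z_g\mid Y(t)],$$

where $Y(t)=(Y_h(t))_{h\in\mathbb Z^d}$. The bridges $(Y(s)-\frac stY(t))_{s\le t}$ are independent of $(Z,Y(t))$. Hence $b_g(t)$ is also the conditional mean of $Z_g$ given the whole path of $Y$ up to time $t$.

Choose a jointly measurable version of the form $b_g(t)=\beta(t,T^gY)$ and define

$$B_g(t)=Y_g(t)-\int_0^tb_g(s)\,ds. \tag{3.1}$$

The coordinates of $B$ are continuous martingales in the filtration of $Y$, with the same brackets as those of $W$. By Lévy's theorem, $B$ is an i.i.d. field of Brownian motions. It is an equivariant function of $Y$. We shall prove that, conversely, $Y$ is a function of $B$.

Apply (2.1) in finite windows and let them increase to $\mathbb Z^d$. Martingale convergence gives

$$\|b_0(t)\|_2\le\sqrt{C_0t}\;\|Z_0\|_2. \tag{3.2}$$

*Step 3. A Lipschitz bound per site.* Let $(Y,Y')$ be any stationary coupling of two copies of $Y$, and put $b'_g(t)=\beta(t,T^gY')$. We claim that

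$$\|b_0(t)-b_0'(t)\|_2\le\frac1t\,\|Y_0(t)-Y_0'(t)\|_2. \tag{3.3}$$

For a cube $\Lambda$, let $b^\Lambda(Y)$ be the conditional mean of $Z_\Lambda$ given $Y_\Lambda(t)$. Set

$$\varepsilon(r)=\mathbb E\bigl|b_0(t)-\mathbb E[Z_0\mid Y_{[-r,r]^d}(t)]\bigr|^2,$$

which tends to $0$ as $r\to\infty$. The quantity $\mathbb E|b_g(t)-b_g^\Lambda(Y)|^2$ is at most $\varepsilon(r)$ if $g+[-r,r]^d\subset\Lambda$, and at most $\mathbb E|Z_0|^2$ in any case. Therefore, as $\Lambda$ grows,

$$\sum_{g\in\Lambda}\mathbb E|b_g(t)-b_g^\Lambda(Y)|^2=o(|\Lambda|).$$

The same holds for $Y'$. On the other hand, Lemma 2.1 gives

$$|b^\Lambda(Y)-b^\Lambda(Y')|\le|Y_\Lambda(t)-Y'_\Lambda(t)|/t.$$

Take $L^2$ norms, divide by $|\Lambda|^{1/2}$ and use stationarity. This proves (3.3).

*Step 4. Uniqueness.* Take $Y$ and $Y'$ conditionally independent given $B$, each with the conditional law determined by (3.1). This coupling is stationary. Put

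$$a(t)=\int_0^t\|b_0(s)-b_0'(s)\|_2\,ds .$$

Both fields satisfy (3.1) with the same $B$, so $\|Y_0(t)-Y_0'(t)\|_2\le a(t)$. By (3.3), $a'(t)\le a(t)/t$ for almost every $t$. Thus $a(t)/t$ is nonincreasing on $(0,\infty)$. By (3.2), $a(t)/t\to0$ as $t\to0$. Hence $a\equiv0$ and $Y=Y'$ almost surely.

Two conditionally independent copies can coincide only when the conditional law is a point mass. So $Y$ is a function of $B$, and so is $Z_0=\lim_{t\to\infty}Y_0(t)/t$, say $Z_0=\Phi(B)$. By stationarity, $Z_g=\Phi(T^gB)$.

*Step 5. Entropy.* Write $\mathcal I$ for mutual information. The formula of Guo, Shamai and Verdú [12] and (2.1) give

$$\mathcal I(Z_\Lambda;Y_\Lambda(t))=\frac12\int_0^t\mathbb E\bigl|Z_\Lambda-\mathbb E[Z_\Lambda\mid Y_\Lambda(s)]\bigr|^2ds\ge|\Lambda|\,\frac{\mathbb E|Z_0|^2}{2C_0}\log(1+C_0t).$$

Choose a map $q$ with finitely many values such that $\mathbb E|Z_0-q(Z_0)|^2\le1/t$, and put $Q_g=q(Z_g)$. Comparison with the Gaussian law $\mathcal N(tQ_\Lambda,tI)$ shows that

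$$\mathcal I(Z_\Lambda;Y_\Lambda(t)\mid Q_\Lambda)\le\frac t2\,\mathbb E|Z_\Lambda-Q_\Lambda|^2\le\frac{|\Lambda|}2.$$

By the chain rule, the factor $Q$ has entropy per site at least

$$\frac{\mathbb E|Z_0|^2}{2C_0}\log(1+C_0t)-\frac12.$$

Since $t$ is arbitrary, $Z$ has infinite entropy. Ornstein's theorems complete the proof. □

**REMARK 3.2.** Convexity alone gives the Lipschitz constant $1/t$ in (3.3). This constant is not integrable at $0$, and it is exactly critical for uniqueness. The dimension-free estimate (3.2) rules out the remaining solutions.

## 4. Singular spectrum: cumulants

### 4.1. Spectral measures of cumulants

For $u_1,\dots,u_k\in\mathcal H$, let $\kappa_k(u_1,\dots,u_k)$ be their joint cumulant. It is symmetric, multilinear and invariant under a simultaneous shift of its arguments.

For a general stationary field, cumulants need not have spectral measures. For a log-concave field they do, and these measures are strongly constrained.

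**LEMMA 4.1.** *Let $k\ge2$ and $u_1,\dots,u_k\in\mathcal H$. There is a complex measure $\omega$ on*

$$\Sigma_k=\{(\theta_1,\dots,\theta_k)\in(\mathbb T^d)^k:\theta_1+\dots+\theta_k=0\}$$

*with $\omega(\Sigma_k)=\kappa_k(u_1,\dots,u_k)$ and the following property. For each $j$, the image of $|\omega|$ under deletion of $\theta_j$ is absolutely continuous with respect to $\bigotimes_{i\ne j}\sigma_{u_i}$.*

PROOF. An orthonormal family in $\mathcal H$ is a centered log-concave vector with identity covariance. Apply Theorem 1.1(b) to the finite-dimensional subspaces of $\mathcal H$ containing $u_j$. It shows that $\kappa_k(u_j,\cdot)$ is bounded for the Hilbert tensor norm. It is therefore represented by a vector $V_j\in\mathcal H^{\otimes(k-1)}$.

By shift invariance,

$$c(g_1,\dots,g_k):=\kappa_k(U^{g_1}u_1,\dots,U^{g_k}u_k)=\Bigl\langle\bigotimes_{i\ne j}U^{g_i-g_j}u_i,\;V_j\Bigr\rangle .$$

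The right side is a matrix coefficient of a representation of $(\mathbb Z^d)^{k-1}$. By the spectral theorem it equals

$$\int e\Bigl(\sum_{i\ne j}(g_i-g_j)\cdot\theta_i\Bigr)\,d\omega_j .$$

Here $\omega_j$ is a complex measure, absolutely continuous with respect to the spectral measure of $\bigotimes_{i\ne j}u_i$, which is $\bigotimes_{i\ne j}\sigma_{u_i}$.

Deletion of $\theta_j$ is a bijection from $\Sigma_k$ onto $(\mathbb T^d)^{k-1}$. Use it to lift $\omega_j$ to $\Sigma_k$. The lifted measure has Fourier coefficients $c$, whatever the value of $j$. So all the lifts are one measure $\omega$, whose total mass is $c(0,\dots,0)$. □

**PROPOSITION 4.2.** *The spaces $\mathcal H_{ac}$, $\mathcal H_{sc}$ and $\mathcal H_{pp}$ are independent.*

PROOF. Let each of $u_1,\dots,u_k$ belong to one of the three spaces, not all to the same one. After relabelling, one of the following holds:

- $\sigma_{u_1}$ is singular and $\sigma_{u_2}$ is absolutely continuous;
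- $\sigma_{u_1}$ is atomic and $\sigma_{u_2}$ has no atoms.

In both cases the reflection $\tau$ of $\sigma_{u_2}*\dots*\sigma_{u_k}$ is singular with respect to $\sigma_{u_1}$.

Consider the marginal of $|\omega|$ in $\theta_1$. Deleting $\theta_2$ shows that it is absolutely continuous with respect to $\sigma_{u_1}$. Deleting $\theta_1$, and using $\theta_1=-\sum_{i\ge2}\theta_i$, shows that it is absolutely continuous with respect to $\tau$. Hence $\omega=0$, and all mixed cumulants vanish.

Now let $u\in\mathcal H_{ac}$, $v\in\mathcal H_{sc}$ and $w\in\mathcal H_{pp}$. The log-Laplace transform of the log-concave vector $(u,v,w)$ is analytic near the origin, and it splits there as a sum of three functions of one variable. So $u,v,w$ are independent. Since they range over linear spaces, the characteristic function of any finite family factorizes. □

### 4.2. Host's lemma

The following result is due to Host [14], who used it to prove that mixing systems with singular spectrum are mixing of all orders. We include a proof of the form we need.

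**LEMMA 4.3.** *Let $\tau_1,\tau_2,\tau_3$ be probability measures on $\mathbb T$, with $\tau_1$ singular and without atoms. Let $\lambda$ be a finite positive measure on $\{x\in\mathbb T^3:x_1+x_2+x_3=0\}$. If its two-dimensional marginals satisfy $\lambda_{ij}\ll\tau_i\otimes\tau_j$ for all $i\ne j$, then $\lambda=0$.*

PROOF. Suppose $\lambda\ne0$. Any two coordinates determine $x$. After restricting $\lambda$ to a suitable set we may thus assume $\lambda_{ij}\le M\tau_i\otimes\tau_j$ for some $M$ and all $i\ne j$.

*Step 1. Replacing the $\tau_i$ by marginals.* Let $\varepsilon$ be a quarter of the mass of $\lambda$. Put $A_i^0=\mathbb T$. Given the sets $A_i^n$, let $\lambda^n$ be the restriction of $\lambda$ to $A_1^n\times A_2^n\times A_3^n$, with marginals $\lambda_i^n$, and put

$$A_i^{n+1}=A_i^n\cap\{d\lambda_i^n/d\tau_i\ge\varepsilon\}.$$

The mass removed at stage $n$ is at most $\varepsilon\sum_i\tau_i(A_i^n\setminus A_i^{n+1})$. The total loss is thus at most $3\varepsilon$, and the decreasing limit of the $\lambda^n$ is nonzero. Its $i$th marginal is carried by $\bigcap_nA_i^n$ and dominates $\varepsilon\tau_i$ there.

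After normalization we have a probability measure, still called $\lambda$, whose marginals $\sigma_i\ll\tau_i$ satisfy

$$\lambda_{ij}\le L\,\sigma_i\otimes\sigma_j\qquad(i\ne j) \tag{4.1}$$

for some constant $L$.

Call an event *common* if, for each $i$, it agrees almost surely with an event depending on $x_i$ alone. By (4.1), a common event $E$ satisfies $\lambda(E)\le L\lambda(E)^2$. The $\sigma$-field of common events is therefore finite modulo null sets. Conditioning on one of its atoms preserves (4.1), with the new marginals. We may thus assume that every common event has probability $0$ or $1$.

*Step 2. Limits of characters.* Write $e_n(x)=e(nx)$. Every sequence of integers has a subsequence along which $e_n\to\chi_i$ weak-$*$ in $L^\infty(\sigma_i)$ for $i=1,2,3$.

By (4.1), $e_n(x_1)e_n(x_2)$ converges to $\chi_1(x_1)\chi_2(x_2)$ weak-$*$ in $L^\infty(\lambda)$. But this product equals $\overline{e_n(x_3)}$. Hence

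$$\chi_1(x_1)\chi_2(x_2)=\overline{\chi_3(x_3)}\qquad\lambda\text{-a.s.},$$

and the same holds after permuting the indices.

The three moduli lie in $[0,1]$, and each is the product of the other two. So they are equal, with value $0$ or $1$. The event on which they equal $1$ is common. Consequently either all the $\chi_i$ vanish, or $|\chi_1|=1$ almost surely. In the second case the convergence holds in the norm of $L^2(\sigma_1)$.

*Step 3. The Fourier coefficients tend to zero.* Put $D(n)=\|e_n-1\|_{L^2(\sigma_1)}$ and $R=\{n:D(n)\le1/2\}$. Then $D$ is subadditive, and

$$\|e_n-e_{n'}\|_{L^2(\sigma_1)}=D(n-n'),\qquad \operatorname{Re}\hat\sigma_1(n)=1-D(n)^2/2 .$$

No weak limit of the family $\{e_n:D(n)\le1\}$ vanishes. By Step 2 this family is relatively compact in $L^2(\sigma_1)$. So there is a finite set $J\subset\mathbb Z$ with $\{D\le1\}\subset J+R$.

Suppose that some $\hat\sigma_i(n)$ does not tend to $0$. By Step 2, $e_n$ converges in $L^2(\sigma_1)$ along a sequence tending to $+\infty$. Taking differences, we find $r\in R$ with $r>\max_{j\in J}|j|$.

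For any $n\in R$ we have $D(n+r)\le1$, so $n+r-j\in R$ for some $j\in J$. This element lies strictly between $n$ and $n+2r$. Hence $R$ has positive upper density. As $|\hat\sigma_1|\ge7/8$ on $R$, Wiener's lemma produces an atom of $\sigma_1$, which is impossible. Therefore $\hat\sigma_i(n)\to0$ for each $i$.

*Step 4. Conclusion.* Since $x_1=-x_2-x_3$, (4.1) shows that $\sigma_1$ is at most $L$ times the reflection of $\sigma_2*\sigma_3$. Likewise $\sigma_2$ is at most $L$ times the reflection of $\sigma_1*\sigma_3$.

Convolve these inequalities with the Poisson kernel of parameter $\rho<1$ and apply Parseval's identity. Put $S_i=\sum_n\rho^{2|n|}|\hat\sigma_i(n)|^2$, and choose $n_0$ such that $|\hat\sigma_3(n)|\le1/(2L)$ for $|n|>n_0$. We obtain

$$S_1\le L^2(2n_0+1)+\tfrac14S_2,\qquad S_2\le L^2(2n_0+1)+\tfrac14S_1 .$$

Thus $S_1$ stays bounded as $\rho\to1$, and $\sigma_1$ has a square-integrable density. This contradicts the singularity of $\tau_1$. □

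### 4.3. Gaussianity of the singular continuous part

**THEOREM 4.4.** *If $d=1$, every element of $\mathcal H_{sc}$ is Gaussian.*

PROOF. Let $u\in\mathcal H_{sc}$ have unit norm, let $\sigma=\sigma_u$, and let $k\ge3$. Take the measure $\omega$ of Lemma 4.1 with $u_1=\dots=u_k=u$. Let $\lambda$ be the image of $|\omega|$ under

$$(\theta_1,\dots,\theta_k)\longmapsto(\theta_1,\ \theta_2,\ \theta_3+\dots+\theta_k).$$

Put $\tau_1=\tau_2=\sigma$ and $\tau_3=\sigma^{*(k-2)}$. Deleting $\theta_3$, $\theta_2$ and $\theta_1$ in turn gives

$$\lambda_{12}\ll\tau_1\otimes\tau_2,\qquad\lambda_{13}\ll\tau_1\otimes\tau_3,\qquad\lambda_{23}\ll\tau_2\otimes\tau_3 .$$

By Lemma 4.3, $\lambda=0$, so $\kappa_k(u,\dots,u)=0$. All cumulants of $u$ of order at least three vanish. Its Laplace transform is finite near the origin, so $u$ is Gaussian. □

**REMARK 4.5.** The assumption $d=1$ is needed. If the $\eta_i$ are independent and uniform on $[-1,1]$, the field $X_{(i,j)}=\eta_i$ on $\mathbb Z^2$ is log-concave and not Gaussian. Its spectral measure is uniform on a circle in $\mathbb T^2$, hence singular continuous.

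## 5. Application: classification of stationary log-concave sequences

PROOF OF THEOREM 1.2. Part (i) is Proposition 4.2. Part (ii) is Theorem 3.1, applied to the log-concave field $X^{ac}$. Part (iii) follows from Theorem 4.4, since $\mathcal H_{sc}$ is a linear space.

We turn to (iv). If $F$ has an atom, the shift has a nonzero eigenvector $u+iv$ with $u,v\in\mathcal H$. The variable $u^2+v^2$ is shift invariant. It is not constant, because the centered log-concave vector $(u,v)$ has a density on a line or on the plane. So $X$ is not ergodic.

Assume that $F$ has no atoms. By (i), the system generated by $X$ is the direct product of those generated by $X^{ac}$ and $X^{sc}$. The Gaussian sequence $\tilde X$ with spectral measure $F$ splits in the same way.

By (iii), $X^{sc}$ and $\tilde X^{sc}$ have the same law. By (ii), $X^{ac}$ and $\tilde X^{ac}$ either both vanish or are both Bernoulli of infinite entropy, hence isomorphic. Thus $X$ is isomorphic to $\tilde X$. Finally, a Gaussian sequence whose spectral measure has no atoms is weakly mixing [6], and in particular ergodic. □

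Every isomorphism invariant of an ergodic log-concave sequence can therefore be computed from its covariance, as in the Gaussian case.

**COROLLARY 5.1.** *Let $X\not\equiv0$ be a centered stationary log-concave sequence.*

(a) *If $X$ is ergodic, it is weakly mixing.*

(b) *$X$ is mixing if and only if $\operatorname{Cov}(X_0,X_n)\to0$, and it is then mixing of all orders.*

(c) *$X$ is a K-automorphism if and only if it is Bernoulli, if and only if $F$ is absolutely continuous.*

(d) *If $X$ is ergodic, its entropy is $0$ when $F$ is singular and $+\infty$ otherwise.*

PROOF. Part (a) was seen in the preceding proof.

In (b), decay of the covariance is clearly necessary. If it holds, then $F$ has no atoms by Wiener's lemma, so $X$ is isomorphic to $\tilde X$. Widely separated blocks of $\tilde X$ are jointly Gaussian with cross-covariances tending to zero, so they are asymptotically independent.

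For (c), Bernoulli shifts are K-automorphisms, and these have Lebesgue spectrum [6]. Theorem 3.1 closes the circle.

Part (d) follows from Theorem 1.2, because a Gaussian system with singular spectral measure has zero entropy [7]. □

## 6. Application: Gibbs measures with convex interactions

The tail $\sigma$-field of a field $X$ is $\bigcap_\Lambda\sigma(X_g:g\notin\Lambda)$, where $\Lambda$ runs over finite sets. Triviality of the tail does not imply the Bernoulli property, even for Markov random fields [13]. It does under convexity, and no spectral condition has to be checked.

**THEOREM 6.1.** *Let $X$ be a nonconstant stationary $\mathbb R^m$-valued field on $\mathbb Z^d$ with trivial tail $\sigma$-field. Assume that for every finite $\Lambda$ the conditional law of $X_\Lambda$ given $X_{\Lambda^c}$ is almost surely log-concave. Then $X$ is isomorphic to a Bernoulli shift of infinite entropy.*

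PROOF. Fix a finite set $\Delta$ and let cubes $\Lambda$ increase to $\mathbb Z^d$. For $\Lambda\supset\Delta$, the conditional law of $X_\Delta$ given $X_{\Lambda^c}$ is a marginal of a log-concave law, hence log-concave. By backward martingale convergence and triviality of the tail, it converges weakly to the law of $X_\Delta$, almost surely. So $X$ is log-concave, and we may center it.

Let $\mathcal H(\Lambda^c)$ be the closed span of the coordinates outside $\Lambda$, and let $u\in\mathcal H$ be orthogonal to it. The cross-spectral measure of $u$ with each coordinate of $X_0$ has only finitely many nonzero Fourier coefficients, so it is absolutely continuous. The projection of $u$ on $\mathcal H_{sc}\oplus\mathcal H_{pp}$ is then orthogonal to every coordinate of $X$, and hence vanishes.

This proves that $\mathcal H_{sc}\oplus\mathcal H_{pp}\subset\mathcal H(\Lambda^c)$ for every finite $\Lambda$. The elements of $\mathcal H_{sc}\oplus\mathcal H_{pp}$ are thus centered and tail measurable, so they are zero. Theorem 3.1 applies. □

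**EXAMPLE 6.2.** Consider a Hamiltonian that is the sum of the translates of a convex function of finitely many spins, with the value $+\infty$ allowed. Its finite-volume Gibbs laws are log-concave, and extremal Gibbs measures have trivial tail. Hence every nondegenerate translation-invariant extremal Gibbs measure is Bernoulli, at every temperature.

The same applies to the gradient field $X_g=(\varphi_{g+e_i}-\varphi_g)_{i\le d}$ of a real-valued random surface with any convex nearest-neighbor potential $V$ (see [25]). This includes $V(x)=|x|$ and the constraint $|x|\le1$, for which the Hamiltonian is not strictly convex.

**REMARK 6.3.** Two questions remain open here. We do not know whether Theorem 1.2(iv) holds for $d\ge2$; the field of Remark 4.5 is not a counterexample, since it is isomorphic to its Gaussian analogue. Also, amenability is used in Step 3 of the proof of Theorem 3.1, and we have no substitute for it on general groups.
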